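\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\OT}{OT}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\MTS}{MTS}
\DeclareMathOperator{\MSS}{MSS}
\DeclareMathOperator{\kSRV}{kSRV}

\begin{document}

\title{The Randomized $k$-Server Conjecture Fails on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
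\maketitle

\begin{abstract}
Bubeck, Coester and Rabani constructed $n$-point metric spaces on which the randomized competitive ratio of metrical task systems (MTS), and of the $k$-server problem with $k=n-1$, is $\Omega(\log^2 n)$. We show that no special metric is needed to exceed $\log n$, and we determine how the exponent depends on the ambient space. For both problems:
\begin{enumerate}
\item On $n$ equally spaced points of the line the ratio is $\Theta(\log^{3/2}n)$. The previous bounds were $\Omega(\log n)$ and $O(\log^2 n)$. Hence the randomized $k$-server conjecture fails on the line, on the circle, and in every nonzero normed space.
\item No $n$-point subset of Hilbert space is asymptotically harder, whatever its dimension and aspect ratio.
\item For $1<p<\infty$, the hardest $n$-point subsets of $\ell_p$ have ratio $\Theta(\log^{2-1/\max\{p,2\}}n)$.
\item A Banach space has $n$-point subsets of ratio $\Omega(\log^2 n)$ if and only if it is not superreflexive.
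\end{enumerate}
One construction gives all the lower bounds. The new upper bounds come from a potential function based on branched transport.
\end{abstract}

\begin{flushright}
\begin{tabular}{l}
{\em All the rivers run into the sea; yet the sea is not full.}\\
\ \ \ \ -- Ecclesiastes 1:7
\end{tabular}
\end{flushright}

\section{Introduction}

Randomization lowers the competitive ratio of paging from $k$ to $\Theta(\log k)$~\cite{FKLMSY91}, and for three decades the same was expected of the $k$-server problem~\cite{MMS88} in every metric space. Bubeck, Coester and Rabani~\cite{BCR23} disproved this conjecture. They built $n$-point graphs on which the ratio is $\Omega(\log^2 n)$, both for $k=n-1$ servers and for metrical task systems~\cite{BLS87}. As a statement about the worst metric space, their theorem is final: MTS always has ratio $O(\log^2 n)$~\cite{BCLL19}, and a recent preprint~\cite{OAI26} gives $O(\log^2 k)$ for $k$ servers in every metric space. These results leave open whether the conjecture holds in familiar spaces such as the line and the plane, and which spaces force the exponent $2$.

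We show that the conjecture fails already on $k+1$ equally spaced points of the line, where the ratio is $\Theta(\log^{3/2}k)$. Thus the $k$-server ratio is $\Omega(\log^{3/2}k)$ in every metric space that contains a segment. More generally, we prove a lower bound in terms of martingales in a normed space (Theorem~\ref{thm:lower}) and an upper bound in terms of its uniform convexity (Theorem~\ref{thm:upper}). They agree in $\ell_p$ for all $1<p<\infty$, where the exponent is $2-1/\max\{p,2\}$. They also show that the $\Omega(\log^2 n)$ bound of~\cite{BCR23} holds inside a Banach space exactly when that space is not superreflexive. Corollary~\ref{cor:main} collects these consequences.

Our upper bound depends on the number of points, and we make no claim about running time. It does not settle the $k$-server problem on the whole real line, whose ratio now lies between $\Omega(\log^{3/2}k)$ and the $O(\log^2 k)$ of~\cite{OAI26}.

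\paragraph{Earlier bounds.}
Fiat and Mendel~\cite{FM00} singled out equally spaced points on the line and proved an $O(\log^2 n)$ bound for MTS there. To our knowledge this had not been improved, and the best lower bound was the $\Omega(\log n)$ of~\cite{BCR23}, which holds in all metrics. The preprint~\cite{Che14} claims an $O(\log k)$ ratio for $k$ servers on the line and the circle; Theorem~\ref{thm:lower} rules this out. Diamond graphs, which resemble the graphs of~\cite{BCR23}, were linked to superreflexivity by Johnson and Schechtman~\cite{JS09}. Christianson~\cite{Chr26} has transferred the construction of~\cite{BCR23} to normed spaces for a different problem, convex body chasing.

\paragraph{Overview of the lower bound proof.}
We keep the central device of~\cite{BCR23}: two branches are advanced in random order, and the one that gets ahead is killed. On the line, a branch of velocity $v$ splits into branches of velocities $v\pm\epsilon$. A race between them raises the online cost by a factor $1+\Omega(\sqrt\epsilon)$. After $m$ nested splits the surviving branch has speed only about $\epsilon\sqrt m$, because the signs cancel. (A similar cancellation underlies the exponent $3/4$ in minimax grid matching~\cite{LS89}.) For $\epsilon\approx m^{-2}$, the $m$ levels together gain a constant factor and add only $m^{-3/2}$ to the relative offline cost. Composing such blocks gives ratio $m^{3/2}$ on $2^{O(m)}$ points. The difficulty on the line is to keep the branches from running into each other.

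\paragraph{Overview of the upper bound proof.}
By minimax we may assume that the input distribution is known, and follow the posterior distribution of a good offline server. This framework is used in~\cite{KMPS26,OAI26}. We connect the posterior and the algorithm's own distribution by a network whose strands can merge, as in branched transport~\cite{Gil67,Xia03}. Merging saves entropy but requires motion. The algorithm moves only when this lowers the energy of the network by more than the move costs, a form of hysteresis also found in~\cite{CM24,CC26}. This bounds its movement at once. The work lies in showing that it never puts much more mass on a point than the posterior does. Uniform convexity keeps the strands nearly straight, so strands that merge early start close together, and this is where the exponent drops below $2$.

\paragraph{Organization.}
Section~\ref{sec:prelim} contains definitions and the results we quote. Section~\ref{sec:basic} constructs one block of the lower bound, and Section~\ref{sec:lower} composes the blocks. Section~\ref{sec:upper}, whose proofs are independent of these two sections, gives the upper bound.

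\section{Preliminaries}\label{sec:prelim}

A randomized online algorithm is $C$-competitive if, for some constant $\kappa$, its expected cost on every fixed input is at most $C\cdot\opt+\kappa$, where $\opt$ is the optimal offline cost. We write $C^{\mathrm P}(M)$ for the infimum of such $C$ for a problem P on a metric space $(M,d)$. Logarithms are natural, and $\OT$ denotes the earthmover distance between measures of equal mass.

\paragraph{The problems.}
In $\MTS$, a server starts at $x_0\in M$. At time $t$ it sees $c_t\colon M\to[0,\infty]$, not identically $\infty$, chooses $x_t$, and pays the movement cost $d(x_{t-1},x_t)$ and the service cost $c_t(x_t)$. In $\MSS$ (metrical service systems) each request is a nonempty subset of $M$, and the server must move into it. In $\kSRV$ each request is a point, and one of $k$ servers must move to it. The last two problems can only become harder when points are added to $M$.

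\begin{proposition}[folklore; see~\cite{BCR23}]\label{prop:red}
If $|M|=k+1$, then $C^{\MTS}(M)\ge C^{\kSRV}(M)\ge C^{\MSS}(M)$.
\end{proposition}

We use Yao's principle in the following form, proved in Appendix~\ref{app:minimax}.

\begin{proposition}\label{prop:minimax}
Fix a finite $M$ and constants $C,\kappa$. Suppose that every finitely supported distribution of $\MTS$ inputs admits an online algorithm of expected cost at most $C\E[\opt]+\kappa$. Then $C^{\MTS}(M)\le C$.
\end{proposition}

\paragraph{Uniform convexity.}
For $2\le p<\infty$, call a normed space $X$ \emph{$p$-convex} with constant $c>0$ if
\[
\Bigl\|\frac{x+y}2\Bigr\|^p+c\,\Bigl\|\frac{x-y}2\Bigr\|^p\le\frac{\|x\|^p+\|y\|^p}2\qquad\text{for all }x,y\in X.
\]
For $1<p<\infty$, the spaces $\ell_p$ and $L_p$ are $\max\{p,2\}$-convex~\cite{Cla36,BCL94}. Applying the definition to a random vector $v$ and its mean, and then Jensen's inequality, gives
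\begin{equation}\label{eq:jensen}
\E\|v\|^p-\|\E v\|^p\ge 2^{1-p}c\,\E\|v-\E v\|^p.
\end{equation}

\paragraph{Trees of vectors.}
An \emph{$(m,\Gamma,V)$-tree} in $X$ is a family of vectors $e(\omega)$, indexed by the sign strings $\omega$ of length less than $m$, such that $1\le\|e(\omega)\|\le\Gamma$ and, for independent uniform signs,
\[
\E\Bigl\|\sum_{i=1}^j\omega_i\,e(\omega_1,\dots,\omega_{i-1})\Bigr\|\le V\qquad\text{for all }j\le m.
\]
Necessarily $V\ge1$. The choice $e\equiv1$ gives an $(m,1,\sqrt m)$-tree in $\R$. Using a new basis vector at each depth gives an $(m,1,m^{1/p})$-tree in $\ell_p$.

\begin{theorem}[James~\cite{Jam72}, Pisier~\cite{Pis75}]\label{thm:JP}
A superreflexive Banach space has an equivalent $p$-convex norm for some $p<\infty$. For any other Banach space there is $\theta>0$ such that, for every $m$, the unit ball contains points $x_\omega$, indexed by the sign strings of length at most $m$, with $x_\omega=\frac12(x_{\omega+}+x_{\omega-})$ and $\|x_{\omega+}-x_{\omega-}\|\ge\theta$ whenever $|\omega|<m$.
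\end{theorem}

In the second case, $e(\omega)=(x_{\omega+}-x_{\omega-})/\theta$ is an $(m,2/\theta,4/\theta)$-tree.

\section{Basic Construction and Analysis}\label{sec:basic}

Fix an $(m,\Gamma,V)$-tree in $X$ and put
\[
K=64\lceil\Gamma\rceil,\qquad R=K^2m,\qquad L_0=4R^2,\qquad L=K^{m-1}L_0 .
\]
We describe a random system of particles and then place the particles in $X$. Their positions will form the requests. Each particle carries a value, which will be a lower bound on the expected future cost of an online server located there.

\subsection{The family of slots}

The interval $[0,L]$ is a \emph{slot}. Let $I=[a,a+|I|]$ be a slot. For each $\ell\in\{L_0,KL_0,K^2L_0,\dots\}$ with $K^2\ell\le|I|$, cut $[a+K\ell,a+K^2\ell]$ into intervals of length $\ell$. These are slots too, the \emph{children} of $I$. They leave only $I\cap[a,a+KL_0]$ uncovered. Every child has length at most $|I|/K^2$, lies in one half of $I$, and does not have $a+|I|/K$ in its interior. The children are short near $a$ because two branches will split there and will at first be close together.

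\begin{lemma}\label{lem:slots}
There are at most $2L/L_0$ slots, and their total length is between $mL/3$ and $mL$.
\end{lemma}

\begin{proof}
Slots of equal length have disjoint interiors, which gives both upper bounds. For a slot $I$ of length $K^iL_0$, let $W_i|I|$ be the total length of the slots contained in $I$, including $I$. Put $W_i=0$ for $i<0$. Then for $i\ge0$,
\[
W_i=1+\sum_{j\ge2}(1-1/K)K^{2-j}\,W_{i-j}.
\]
The coefficients form a probability distribution on $j$ with mean at most $3$. By induction $W_i\ge(i+1)/3$.
\end{proof}

\subsection{The hard process}

A \emph{particle} $x$ has an \emph{age} $\tau(x)\in\{0,\dots,L\}$. A slot is \emph{current} for $x$ if it has $\tau(x)$ in its interior, and $x$ carries a sign $\sigma_I$ for every current slot $I$.

Let $S_*$ be the final position of a simple random walk that starts at $0$ and stops on reaching $\pm R$ or after $R^2$ steps. Since $\E S_*^2$ is the expected number of steps, and one of the two stopping events has probability at least $1/2$, we have $\E S_*^2\ge R^2/2$. Hence $\E S_*^+=\frac12\E|S_*|\ge R/4$.

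Put $h_I=|I|/L_0$. A particle $x$ has a \emph{bonus} $b_I(x)$ for every slot $I$. The bonus equals $h_I\E S_*^+$ before $x$ enters $I$ and equals $0$ once $x$ has left. In between it varies, as described below, in $[0,Rh_I]=[0,|I|/(4R)]$. The \emph{value} of $x$ in a slot $I$ containing its age is
\[
\Psi_I(x)=\max I-\tau(x)+\sum_{J\subseteq I}b_J(x),
\]
and we write $\Psi=\Psi_{[0,L]}$. If $\tau(x)\le\tau(y)$ both lie in $I$, then $b_J(y)\le b_J(x)$ unless $J$ is current for $y$. The current slots inside $I$ have total length at most $2|I|$, so
\begin{equation}\label{eq:age}
\tau(y)-\tau(x)\le\Psi_I(x)-\Psi_I(y)+\frac{|I|}{2R}.
\end{equation}

The process has three kinds of steps. An \emph{advance} raises the age of one particle by $1$, and so lowers its value by $1$. If the particle thereby enters the interior of a slot, it becomes two particles, one of each sign. A \emph{flip} changes each value by a random amount of conditional mean zero. A \emph{kill} removes some particles.

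A \emph{run} on $I=[a,a+|I|]$ leads from a single particle of age $a$ to a single particle of age $a+|I|$. Call such a process \emph{$r$-steady} if it has a \emph{level}: a nonincreasing quantity, determined by the history, that drops by at most $r$ per step, is within $r$ of the value of every particle present, and equals the value of the single particle at the start and at the end. We define runs recursively and show at the same time that the run on $I$ is $2h_I$-steady for the values $\Psi_I$.

Write $h=h_I\ge 1$. In the \emph{track} of $I$, a particle advances through the uncovered part of $I$, and then independent runs on the children are executed from left to right. Concatenating their levels, shifted by constants, shows that the track is $h$-steady for the values $\Psi_I-b_I$. The run on $I$ consists of two copies of the track, its \emph{sides}, distinguished by the sign $\sigma_I$.

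\paragraph{Stage 1:}
Both sides execute the track with the same random choices up to age $a+|I|/K$. The first advance creates both sides. Every later advance is made first on side $+$ and then on side $-$. Flips and kills are simultaneous.

\paragraph{Stage 2:}
From now on the tracks use independent random choices. Let $\lambda_0$ be their common level. Reveal a fresh copy of the stopped walk one step at a time, and let $n_\sigma$ count its steps of sign $\sigma$ so far. Each step of the walk is a flip, which sets the bonus $b_I$ on side $\sigma$ to
\[
b^\sigma=h\,\E\bigl[(\sigma S_*)^+\bigm|\text{steps so far}\bigr]\qquad(\sigma=\pm).
\]
After a step of sign $\sigma$, continue the track of side $\sigma$ until its level is at most $\lambda_0-hn_\sigma$.

\paragraph{Stage 3:}
Kill the side $\sigma$ with $\sigma S_*>0$, or a uniformly random side if $S_*=0$. The other side has $b_I=0$. Finish its track.

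\begin{lemma}\label{lem:steady}
The run on $I$ is well defined and $2h$-steady. In Stage 2, all ages lie in $[a+|I|/K,\,a+|I|/2]$.
\end{lemma}

\begin{proof}
In Stage 1, use the level of the track of side $+$ plus the initial bonus of $I$. All values are within $h+1\le2h$ of it.

In Stage 2, use $\lambda=\lambda_0-hn_\sigma+b^\sigma$. This does not depend on $\sigma$, because $b^+-b^-=h(n_+-n_-)$. By the monotone coupling of stopped walks, a step of sign $\sigma$ does not decrease $b^\sigma$ and does not increase $b^{-\sigma}$. The two expressions for $\lambda$ then show that it drops by an amount in $[0,h]$. The level of the track of side $\sigma$ stays within $h$ of $\lambda_0-hn_\sigma$, so all values are within $2h$ of $\lambda$. In total $\lambda$ drops by at most $R^2h=|I|/4$. By~\eqref{eq:age}, no age exceeds
\[
a+|I|/K+|I|/4+2h+|I|/(2R)\le a+|I|/2 .
\]
In particular neither track runs out.

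In Stage 3, use the level of the surviving track. At the kill it lies in $(\lambda-h,\lambda]$.
\end{proof}

\subsection{The embedding}

Let $I_1\supset\dots\supset I_j$ be the current slots of a particle $x$. Put $\omega_i=\sigma_{I_i}$ if $I_{i+1}$ lies in the first half of $I_i$, and $\omega_i=-\sigma_{I_i}$ otherwise. Define
\[
\pos(x)=\sum_{i=1}^j\sigma_{I_i}\,g_{I_i}(\tau(x))\,e(\omega_1,\dots,\omega_{i-1}),\qquad
g_I(\tau)=K^2\Bigl(1+\frac{\dist(\tau,\partial I)}{L_0}\Bigr).
\]
Since $g_I\le\frac32K^2h_I$, the terms coming from a slot $J$ and the slots inside it have total norm at most $2\Gamma K^2h_J$.

\begin{lemma}\label{lem:sep}
Any two particles $x,y$ present at the same time in the run on $[0,L]$ satisfy
\[
\|\pos(x)-\pos(y)\|\ge|\Psi(x)-\Psi(y)|+5 .
\]
\end{lemma}

\begin{proof}
The particles lie on opposite sides of a run on some slot $I$, which is in Stage 1 or 2. Put $u=|I|/K$ in Stage 2. In Stage 1, put $u=K|J|$ while a child $J$ is being run, and $u=L_0$ in the uncovered part. In each case $u\ge L_0/K$, we have $g_I\ge K^2u/L_0$ at both ages, and any child of $I$ that is current for $x$ or $y$ has length at most $u/K$. Moreover,
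\begin{equation}\label{eq:mismatch}
|\Psi(x)-\Psi(y)|\le 4Ku/L_0\qquad\text{and}\qquad|\tau(x)-\tau(y)|\le Ku/R .
\end{equation}
Indeed, by Lemma~\ref{lem:steady} the values differ by at most $4h_I$, $4h_J+1$ and $1$ in the three cases. By~\eqref{eq:age}, applied to $I$ or to $J$ in the first two cases, the ages differ by at most $|I|/R$, $|J|/R$ and $1$.

Now split $\pos(x)-\pos(y)$ by slots. The term of $I$ has norm at least $2K^2u/L_0$. The slots inside $I$ contribute at most $4\Gamma Ku/L_0$. On the fewer than $m$ slots enclosing $I$, the two particles have the same signs and the same vectors. These slots therefore contribute at most $m\Gamma K^2|\tau(x)-\tau(y)|/L_0\le\Gamma Ku/L_0$. Hence the distance is at least $K^2u/L_0$. This exceeds the first bound in~\eqref{eq:mismatch} by at least $K-4\ge5$.
\end{proof}

\subsection{The cost of following the survivor}

The \emph{survivor} is the line of ancestors of the final particle. It advances $L$ times, and it starts and ends at the origin.

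\begin{lemma}\label{lem:survivor}
The expected distance travelled by the survivor is at most $LV/m^2$.
\end{lemma}

\begin{proof}
Let $I_1\supset\dots\supset I_j$ be the slots containing $[\tau,\tau+1]$. Put $\omega_i=\pm\sigma_{I_i}$ according to whether this interval lies in the first or the second half of $I_i$. The advance from age $\tau$ moves the survivor by
\[
\frac{K^2}{L_0}\sum_{i=1}^j\omega_i\,e(\omega_1,\dots,\omega_{i-1}),
\]
plus a vector of norm at most $\Gamma K^2$ for each slot that it enters or leaves. The surviving side of a run is uniform and independent of the random choices of its tracks. So the $\omega_i$ are independent uniform signs. By Lemma~\ref{lem:slots}, the expected total is at most $(V+4\Gamma)K^2L/L_0\le LV/m^2$.
\end{proof}

\section{\texorpdfstring{\boldmath An $\Omega(\log^{3/2}n)$ Lower Bound for $\MSS$ in Every Normed Space}{A Lower Bound for MSS in Every Normed Space}}\label{sec:lower}

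\begin{theorem}\label{thm:lower}
If $X$ contains an $(m,\Gamma,V)$-tree, then it contains a set $M$ of $2^{O(m)}$ points with $C^{\MSS}(M)=\Omega(m^2/V)$. The implicit constants depend only on $\Gamma$. For $X=\R$ and $e\equiv1$, the set can be taken to be an arithmetic progression. In particular,
\[
C^{\MSS}(\{1,\dots,n\})=\Omega(\log^{3/2}n).
\]
\end{theorem}

We will improve request sequences of the following kind, one block at a time.

\begin{definition}
A \emph{loop} is a random sequence of finite sets $\rho_0,\dots,\rho_N$ in the unit ball of $X$, together with functions $\Theta_i\colon\rho_i\to[0,2]$. Both are adapted to a filtration $(\cF_i)$ of a finite probability space. We require $\rho_0=\rho_N=\{0\}$, $\Theta_0(0)=1$, $\Theta_N(0)=0$, and
\begin{equation}\label{eq:cert}
\E\Bigl[\min_{y\in\rho_{i+1}}\bigl(\|x-y\|+\Theta_{i+1}(y)\bigr)\Bigm|\cF_i\Bigr]\ge\Theta_i(x)\qquad\text{for all }x\in\rho_i .
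\end{equation}
The \emph{price} of the loop is its expected optimal offline cost. Its \emph{support} is the set of points that can occur in a request.
\end{definition}

By~\eqref{eq:cert}, every online algorithm pays at least $1$ in expectation on a loop. Sequences of random length are padded by repeating the last request.

\begin{lemma}\label{lem:boost}
Given an $(m,\Gamma,V)$-tree and a loop of price $\pi$, there is a loop of price at most
\[
\frac{\pi+V/m^2}{1+K^{-3}}
\]
whose support is larger by a factor $2^{O(m)}$. If $X=\R$, $e\equiv1$, and the old support lies in $Q^{-1}\Z$ for an integer $Q$, then the new one lies in $(Q')^{-1}\Z$ for an integer $Q'\le2^{O(m)}Q$.
\end{lemma}

We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Start with the loop $\{0\},\{x\},\{0\}$, where $\|x\|=1/2$. It has price $1$. Let $\gamma=(1+K^{-3})^{1/3}$, $r=\lceil\log_\gamma m\rceil$ and $m_j=\lceil m\gamma^{-j}\rceil$. Truncating the given tree yields an $(m_j,\Gamma,V)$-tree. Apply Lemma~\ref{lem:boost} with $m_r,m_{r-1},\dots,m_0$, in this order. As $\sum_jm_j=O(m)$, the final support has $2^{O(m)}$ points. On the line it lies in $Q^{-1}\Z\cap[-1,1]$ with $Q=2^{O(m)}$. The final price is at most
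\[
\gamma^{-3r}+\sum_{j=0}^r\gamma^{-3j}\frac V{m_j^2}\le\frac1{m^3}+\frac V{m^2}\sum_{j\ge0}\gamma^{-j}=O\Bigl(\frac V{m^2}\Bigr).
\]
Independent repetitions of this loop make the additive constant in the competitive ratio irrelevant.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:boost}]
Execute the run on $[0,L]$. At the start and after each step, request the positions of the particles present, and give $\pos(x)$ the value $\Psi(x)$. Before each advance of a particle $x$, insert an independent copy $(\rho_i,\Theta_i)$ of the given loop around it. That is, request $\pos(x)+\rho_i$ together with the positions of all other particles, and give $\pos(x)+z$ the value $\Psi(x)-1+\Theta_i(z)$. We check that these values satisfy~\eqref{eq:cert}.
\begin{itemize}
\item After a flip, Lemma~\ref{lem:sep} shows that the minimum is attained by staying put, and the expected value is unchanged.
\item For a kill, apply Lemma~\ref{lem:sep} to the state before it.
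\item During an inserted loop, a server at another particle attains the minimum by staying put. For a server in $\pos(x)+\rho_i$, distance plus new value is at most $\Psi(x)+3$ for a move within the loop, and at least $\Psi(x)+4$ for a move to another particle. So~\eqref{eq:cert} is inherited from the given loop.
\item After the inserted loop, $\pos(x)$ has value $\Psi(x)-1$ and is replaced by one or two points of that same value. For a server at $\pos(x)$, apply Lemma~\ref{lem:sep} to the state before the advance. For a server elsewhere, apply it to the state after.
\end{itemize}

By Lemma~\ref{lem:slots}, the initial value is at least
\[
L+\frac{mL}3\cdot\frac1{16R}\ge(1+K^{-3})L=:L',
\]
and $L'$ is an integer. All values lie in $[0,2L]$, and all requested points have norm at most $2\Gamma K^2L/L_0+1\le L$. Multiplying all values by a constant in $[0,1]$ preserves~\eqref{eq:cert}, so we may assume that the initial value is exactly $L'$. Dividing points and values by $L'$ now gives a loop.

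An offline server can follow the survivor, serve optimally the $L$ loops inserted around it, and stay put during all others. Before rescaling, its expected cost is at most $L\pi+LV/m^2$ by Lemma~\ref{lem:survivor}. This gives the price. A position is determined by an age and at most $m$ signs, so the support grows by a factor of at most $2^m(L+1)$. On the line, positions lie in $L_0^{-1}\Z$, and we can take $Q'=L'L_0Q$.
\end{proof}

\section{\texorpdfstring{\boldmath A Matching Upper Bound for $\MTS$}{A Matching Upper Bound for MTS}}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $X$ be $p$-convex with constant $c$. Every $n$-point set $M\subset X$, $n\ge 2$, satisfies
\[
C^{\MTS}(M)=O(\log^{2-1/p}n),
\]
where the implicit constant depends only on $p$ and $c$.
\end{theorem}

Before the proof, we combine the two theorems. Let $C_n(X)$ be the supremum of $C^{\MTS}(M)$ over the $n$-point sets $M\subset X$.

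\begin{corollary}\label{cor:main}
The following statements hold for $\MTS$, and also for $\MSS$ and for $\kSRV$ with $k=n-1$.
\begin{enumerate}
\item The ratio on $\{1,\dots,n\}\subset\R$ is $\Theta(\log^{3/2}n)$.
\item For $1<p<\infty$, both $C_n(\ell_p)$ and $C_n(L_p)$ are $\Theta(\log^{2-1/\max\{p,2\}}n)$.
\item If a Banach space $X$ is superreflexive, then $C_n(X)=O(\log^{2-\epsilon}n)$ for some $\epsilon>0$. Otherwise, as for $\ell_1$ and $\ell_\infty$, $C_n(X)=\Theta(\log^2n)$.
\item The ratio on every $n$-point tree metric is $O(\log^{3/2}n\,\sqrt{\log\log n})$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:red}, we need lower bounds for $\MSS$ and upper bounds for $\MTS$. For the former, apply Theorem~\ref{thm:lower} with $m=\Theta(\log n)$ to the trees of Section~\ref{sec:prelim}. For the latter, distorting a metric by a factor $D$ changes the ratio by a factor of at most $D$. So items 1--3 follow from Theorems~\ref{thm:upper} and~\ref{thm:JP} and the $O(\log^2n)$ bound for all metrics~\cite{BCLL19}. Item 4 uses Matou\v sek's theorem~\cite{Mat99} that $n$-point tree metrics embed into $\ell_2$ with distortion $O(\sqrt{\log\log n})$.
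\end{proof}

To prove Theorem~\ref{thm:upper}, replace $X$ by the span of $M$ and put $\Delta=\diam M$. By Proposition~\ref{prop:minimax} we may fix a finitely supported input distribution. Pad all inputs to a common length $T$ with zero cost functions, and let $\cF_t$ be generated by $c_1,\dots,c_t$. Section~\ref{sec:comparator} chooses the offline server to follow. Section~\ref{sec:algorithm} defines the algorithm and reduces the theorem to Lemma~\ref{lem:main}, which is proved in Sections~\ref{sec:shape} and~\ref{sec:domination}.

\subsection{An offline server without small posterior masses}\label{sec:comparator}

Let $\eta=n^{-2}$. Call a distribution on $M$ \emph{coarse} if all its nonzero masses are at least $\eta$.

\begin{lemma}\label{lem:coarse}
There is a random offline trajectory $Z_0=x_0,Z_1,\dots,Z_T$ of expected cost at most $11\E[\opt]+13\Delta$ such that the conditional law $\mu_t$ of $Z_t$ given $\cF_t$ is always coarse.
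\end{lemma}

\begin{proof}
The work function is defined by $w_0(x)=d(x_0,x)$ and $w_t(x)=\min_y\{w_{t-1}(y)+c_t(y)+d(y,x)\}$. It is $1$-Lipschitz and nondecreasing in $t$, and $\min w_T=\opt$. If $w_t(x)<w_t(y)+d(x,y)$ for all $y\ne x$, then the minimum defining $w_t(x)$ is attained at $y=x$, so
\begin{equation}\label{eq:service}
c_t(x)=w_t(x)-w_{t-1}(x).
\end{equation}

Let $Y_T$ minimize $w_T$. Going backwards, let $Y_{t-1}$ minimize $w_{t-1}(y)+\frac12d(y,Y_t)$. Then
\begin{equation}\label{eq:robust}
w_t(Y_t)\le w_t(y)+\tfrac12d(y,Y_t)\qquad\text{for all }t\text{ and }y.
\end{equation}
In particular $Y_0=x_0$, and~\eqref{eq:service} holds at $Y_t$. Hence $c_t(Y_t)+\frac12d(Y_{t-1},Y_t)\le w_t(Y_t)-w_{t-1}(Y_{t-1})$, and $Y$ costs at most $2\opt$.

For each $x\in M$ define an online trajectory $D=D^x$. Put $D_0=x_0$, and let $D_t$ minimize
\[
w_t(y)+\tfrac34d(x,y)+\tfrac18d(D_{t-1},y).
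\]
Since $\frac34+\frac18<1$, equation~\eqref{eq:service} holds at $D_t$. So the service cost of $D$ is at most $\sum_yw_T(y)\le n(\opt+\Delta)$. Comparing $D_t$ with the candidate $D_{t-1}$ and summing over $t$ gives
\[
\tfrac18\sum_td(D_{t-1},D_t)\le\Delta+\sum_t(w_t-w_{t-1})(D_{t-1})\le\Delta+n(\opt+\Delta).
\]
Since $\frac34-\frac18>\frac12$, inequality~\eqref{eq:robust} shows that $D^x_t=x$ whenever $Y_t=x$.

Using randomness independent of the input, let $Z=D^x$ with probability $\eta$ for each $x$, and let $Z=Y$ otherwise. The cost bound follows. The points $D^x_t$ are determined by $\cF_t$. Each has $\mu_t$-mass at least $\eta$, and $Z_t$ is always one of them.
\end{proof}

\subsection{Networks and the algorithm}\label{sec:algorithm}

Put
\[
\ell=\log\frac2\eta,\quad\delta=\frac1{1000\,\ell},\quad\epsilon=\delta^{1/p},\quad\zeta=\frac\delta\epsilon,\quad H=4\Delta,\quad\Lambda=2^p+2,\quad C=\frac A{\delta\zeta}.
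\]
Here $A\ge1$ is the constant of Lemma~\ref{lem:distance} below, which depends only on $p$ and $c$. Thus $C=O(\log^{2-1/p}n)$ and $\zeta\le\sqrt\delta\le1/40$. For $a,q\ge0$ with $s=a+q\le2$, define
\[
\lambda(s)=\log\frac2{\max\{s,\eta\}}\in[0,\ell],\qquad\psi(a,q)=a\log\frac2s-2\delta\int_0^s\lambda ,
\]
with $\psi(0,0)=0$. The function $\psi$ is continuous. It is concave in $a$, since $\partial_a\psi$ is continuous for $s>0$ and $\partial_a^2\psi\le-1/s+2\delta/s$ for $s\ne\eta$. For $s>0$,
\begin{equation}\label{eq:marginal}
\partial_q\psi=q/s-1-2\delta\lambda(s).
\end{equation}
Because $\int_0^s\lambda$ is subadditive in $s$, any decomposition $(a,q)=\sum_D(a_D,q_D)$ satisfies
\begin{equation}\label{eq:split}
\sum_D\psi(a_D,q_D)-\psi(a,q)\le\sum_Da_D\log\frac s{s_D},\qquad\text{where }s_D=a_D+q_D.
\end{equation}
The term of $D$ on the right is at most $s-s_D$. If $a_D=0$ or $a_D\ge\eta$, it equals $a_D(\lambda(s_D)-\lambda(s))$. So splitting off a single such part $D$ increases the sum of the $\psi$ terms by at most
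\begin{equation}\label{eq:splitone}
a_D\bigl(\lambda(s_D)-\lambda(s)\bigr)+s_D .
\end{equation}

\begin{definition}
A \emph{network} $\cN$ has $n+1$ \emph{strands}. Strand $i$ has a mass $q_i\ge0$, where $\sum_iq_i=1/100$, and a continuous piecewise affine path $z_i\colon[0,H]\to X$ with $z_i(0)\in M$. At each \emph{height} $h\in[0,H)$ there is a partition $\cP(h)$ of the strands into \emph{blocks}. The partitions are right-continuous in $h$ and get coarser as $h$ grows. Strands in the same block of $\cP(h)$ have the same position at height $h$. The measure $\nu_\cN$ on $M$ is obtained by placing mass $q_i$ at $z_i(0)$ for every $i$.
\end{definition}

Let $\mu$ be a distribution on $M$, and let $f$ assign each point of $M$ to a strand. For a set $B$ of strands put
\[
a_B=\mu(f^{-1}(B)),\qquad q_B=\sum_{i\in B}q_i,\qquad s_B=a_B+q_B,\qquad g_B=a_B+\delta q_B .
\]
Let $v_B(h)$ be the common right derivative of the paths in a block $B\in\cP(h)$. The \emph{energy} is
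\begin{equation}\label{eq:energy}
\int_0^H\sum_{B\in\cP(h)}\Bigl(g_B\|v_B(h)\|^p+\delta\,\psi(a_B,q_B)\Bigr)\,dh+\Lambda\sum_{x\in M}\mu(x)\,\|x-z_{f(x)}(0)\| .
\end{equation}
Let $\Phi(\cN,\mu)$ be its minimum over $f$. At every height the $\psi$ terms sum to at least $-3\delta\ell$, so $\Phi\ge-H$.

\begin{lemma}\label{lem:potential}
The function $\Phi(\cN,\cdot)$ is concave and $\Lambda$-Lipschitz with respect to $\OT$.
\end{lemma}

\begin{proof}
It is a minimum of concave functions. Let $f$ be optimal for $\mu$, and couple $\mu$ optimally with $\mu'$. For each $x'$ in the support of $\mu'$, draw $x$ from the coupling conditioned on $x'$, and put $f'(x')=f(x)$. The expected mass that $(f',\mu')$ assigns to each strand equals the mass that $(f,\mu)$ assigns to it. By concavity, the integral in~\eqref{eq:energy} does not increase in expectation. The last term increases by at most $\Lambda\OT(\mu,\mu')$ in expectation.
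\end{proof}

Call $\cN$ \emph{stable} for $\mu$ if $C\Phi(\cN,\mu)\le C\Phi(\cN',\mu)+\OT(\nu_\cN,\nu_{\cN'})$ for every network $\cN'$.

\begin{lemma}\label{lem:main}
If $\mu$ is coarse and $\cN$ is stable for $\mu$, then $\nu_\cN(x)\le\mu(x)$ for all $x\in M$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\cN_0$ have all strands separate and at rest at $x_0$. Write $\nu_t=\nu_{\cN_t}$, and let $\cN_t$ minimize
\[
C\Phi(\cN,\mu_t)+\OT(\nu_{t-1},\nu_\cN).
\]
A minimizer exists by Appendix~\ref{app:exist}, and it is stable for $\mu_t$ by the triangle inequality. The algorithm keeps its server distributed as $100\,\nu_t$, moving by optimal couplings. By Lemma~\ref{lem:main}, its expected service cost is at most $100$ times that of $Z$.

Let $\mu_t^-$ be the conditional law of $Z_{t-1}$ given $\cF_t$. Then $\E[\mu_t^-\mid\cF_{t-1}]=\mu_{t-1}$ and $\E\OT(\mu_t^-,\mu_t)\le\E d(Z_{t-1},Z_t)$. The choice of $\cN_t$ and Lemma~\ref{lem:potential} give
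\begin{align*}
\E\OT(\nu_{t-1},\nu_t)&\le C\,\E\bigl[\Phi(\cN_{t-1},\mu_t)-\Phi(\cN_t,\mu_t)\bigr]\\
&\le C\,\E\bigl[\Phi(\cN_{t-1},\mu_{t-1})-\Phi(\cN_t,\mu_t)+\Lambda\,d(Z_{t-1},Z_t)\bigr].
\end{align*}
Sum over $t$, using $\Phi(\cN_0,\mu_0)\le H$, $\Phi\ge-H$ and Lemma~\ref{lem:coarse}. The total expected cost is $O(C\Lambda)(\E[\opt]+\Delta)$, uniformly in the input distribution. Proposition~\ref{prop:minimax} completes the proof.
\end{proof}

\subsection{The shape of a stable network}\label{sec:shape}

Fix a coarse $\mu$, a stable $\cN$ and an optimal $f$. By stability, no change of $\cN$ and $f$ that preserves $\nu_\cN$ can lower the energy.

We make three changes that preserve $\nu_\cN$ and do not raise the energy, and hence preserve stability. First, in each block of $\cP(0)$, move all mass and all assigned points to one strand. Second, call strand $i$ \emph{idle} if $s_{\{i\}}=0$, and make each idle strand a singleton at all heights. Third, make the path of each block affine over its lifetime, keeping its endpoints. Now $\cP(0)$ consists of singletons. We ignore idle strands until the end of Section~\ref{sec:domination}.

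Let $B=B_i(h)$ be the block of strand $i$ at height $h$, and write
\[
v_i(h)=v_B(h),\qquad\lambda_i(h)=\lambda(s_B),\qquad r_i(h)=\frac{q_B}{s_B},\qquad\beta_i(h)=\mathbf 1\bigl[r_i(h)>\tfrac12\bigr].
\]
The function $\lambda_i$ is nonincreasing. Since $\mu$ is coarse, each $a_B$ is $0$ or at least $\eta$.

\begin{lemma}\label{lem:average}
Let $0<u<h<H$ and $B=B_i(h)$. Draw $j\in B$ with probability $g_{\{j\}}/g_B$. Then
\[
\E\bigl[\|v_j(u)\|^p-\delta\lambda_j(u)\bigr]\le\|v_i(h)\|^p-\delta\lambda_i(h).
\]
If $r_i(h)\le1/4$, then also $\E[r_j(u)+\zeta\beta_j(u)]\le r_i(h)$.
\end{lemma}

\begin{proof}
Write $\psi_D=\psi(a_D,q_D)$. A block $D$ with lifetime $\theta$ and displacement $y$ contributes $g_D\|y\|^p\theta^{1-p}+\delta\psi_D\theta$ to the energy. Vary the height of one merge, keeping the positions of the endpoints of all blocks fixed. The derivative of the energy must vanish. This says that $(p-1)g_D\|v_D\|^p-\delta\psi_D$ is additive under merges. Let $D$ range over the blocks of $\cP(u)$ inside $B$. By~\eqref{eq:split} and $a_D\le g_D$,
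\[
\sum_Dg_D\|v_D\|^p-g_B\|v_B\|^p=\frac\delta{p-1}\Bigl(\sum_D\psi_D-\psi_B\Bigr)\le\delta\sum_Dg_D\bigl(\lambda(s_D)-\lambda(s_B)\bigr).
\]
This is the first claim.

For the second, put $r_D=q_D/s_D$. Then $g_Dr_D=q_D-(1-\delta)s_Dr_D^2$, so
\[
\sum_Dg_Dr_D-g_Br_B=-(1-\delta)\sum_Ds_D(r_D-r_B)^2.
\]
If $r_B\le1/4$, then $\sum_Dg_D\mathbf 1[r_D>1/2]\le16\sum_Ds_D(r_D-r_B)^2$. The claim follows because $16\zeta\le1-\delta$.
\end{proof}

The next lemma is the only place where uniform convexity is used.

\begin{lemma}\label{lem:distance}
There is $A=A(p,c)\ge1$ such that, if $h\le H/4$ and $j\in B_i(h)$, then
\[
\|z_i(0)-z_j(0)\|\le A\int_0^h\Bigl(\epsilon\bigl(\lambda_i(u)+\lambda_j(u)-2\lambda_i(4h)\bigr)+\beta_i(u)+\beta_j(u)\Bigr)\,du .
\]
\end{lemma}

\begin{proof}
Let $0<u\le H/4$ and $D=B_i(u)$. Keep $D$ separate from the other strands up to height $4u$, and send it straight from $z_i(u)$ to $z_i(4u)$, with velocity $\bar v$. This cannot lower the energy. So by~\eqref{eq:splitone},
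\[
\frac1{3u}\int_u^{4u}\|v_i\|^p-\|\bar v\|^p\le\delta\bigl(\lambda_i(u)-\lambda_i(4u)\bigr)+\frac{\delta s_D}{g_D}.
\]
The last term is always at most $1$, and it is at most $2\delta$ if $\beta_i(u)=0$. Let $A_0=(2^{p-1}/c)^{1/p}$. By~\eqref{eq:jensen} and H\"older's inequality,
\[
\frac1{3u}\int_u^{4u}\|v_i-\bar v\|\le A_0\,\alpha_i(u),\qquad\text{where }\alpha_i(u)=\epsilon\bigl(2+\lambda_i(u)-\lambda_i(4u)\bigr)+\beta_i(u).
\]
Let $y_i(u)=2z_i(u)-z_i(2u)$, the linear extrapolation of the strand to height $0$. Then
\[
\|y_i(u)-y_i(2u)\|=\Bigl\|\int_{2u}^{4u}(v_i-\bar v)-2\int_u^{2u}(v_i-\bar v)\Bigr\|\le6A_0\,u\,\alpha_i(u),
\]
and $y_i(u)\to z_i(0)$ as $u\to0$. The same holds for $j$.

Suppose $j\neq i$, and let $h^*\le h$ be the height at which the two strands merge. For $u\in[h^*,2h^*]$ we have $y_i(u)=y_j(u)$, and therefore
\[
\|z_i(0)-z_j(0)\|\le6A_0\sum_{l\ge1}2^{-l}u\,(\alpha_i+\alpha_j)(2^{-l}u).
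\]
Averaging over $u\in[h^*,2h^*]$ with density $1/(u\log2)$ gives
\[
\|z_i(0)-z_j(0)\|\le9A_0\int_0^{h^*}(\alpha_i+\alpha_j).
\]

Let $G(u)\ge0$ be the integrand in the lemma, so that $\alpha_i+\alpha_j\le4\epsilon+G$ on $(0,h]$. For $u<h^*$, the blocks $B_i(u)$ and $B_j(u)$ are disjoint subsets of $B=B_i(4u)$. One of them, say $D$, has $s_D\le s_B/2$. If $a_D=0$, then its indicator $\beta$ equals $1$. Otherwise $s_D\ge\eta$, and $\lambda(s_D)\ge\lambda(s_B)+\log2$. In both cases $G(u)\ge\epsilon\log2$. Thus $\alpha_i+\alpha_j\le7G$ on $(0,h^*)$, which proves the lemma. (Here and below, $\lambda_i(H)$ means the left limit.)
\end{proof}

\subsection{\texorpdfstring{Proof of Lemma~\ref{lem:main}}{Proof of the main lemma}}\label{sec:domination}

Fix a strand $i$ with $q_i>0$. We show first that $q_i\le a_{\{i\}}$, and then that all of $a_{\{i\}}$ comes from the point $z_i(0)$.

Put $\chi_j=\|v_j\|^p+r_j-2\delta\lambda_j$. By~\eqref{eq:marginal}, shifting mass from $q_i$ to $q_j$ changes the energy at rate $\delta\int_0^H(\chi_j-\chi_i)$. It moves $\nu_\cN$ at rate $\|z_i(0)-z_j(0)\|$. Stability therefore gives
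\begin{equation}\label{eq:exchange}
\int_0^H(\chi_i-\chi_j)\le\frac\zeta A\,\|z_i(0)-z_j(0)\|\qquad\text{for every non-idle }j .
\end{equation}
Define
\[
\phi=\|v_i\|^p+r_i-\zeta\beta_i-3\delta\lambda_i,\qquad F(h)=\frac1h\int_0^h\phi .
\]
Since $\delta\ell=0.001$ and $\zeta\le1/40$,
\begin{equation}\label{eq:phi}
\|v_i\|^p-0.003\le\phi\le\chi_i,\qquad\text{and}\qquad\phi(h)>\tfrac15\ \text{ whenever }r_i(h)>\tfrac14 .
\end{equation}
We will prove that $F<1/5$ on $(0,H/4]$, starting from the top.

\paragraph{The top.}
Leaving all strands separate and at rest would make the integral in~\eqref{eq:energy} at most $\delta\ell H$. Hence $\int_0^H\sum_Bg_B\|v_B\|^p\le2\delta\ell H$. Also $\sum_Bg_Br_B\le\sum_Bq_B=0.01$ at every height, and $\sum_Bg_B\ge1$. Averaging~\eqref{eq:exchange} over all $j$, with weights proportional to $g_{\{j\}}$, gives
\[
\int_0^H\chi_i\le(2\delta\ell+0.01)H+\zeta\Delta\le0.02\,H.
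\]
By~\eqref{eq:phi}, $F(H/4)\le4\,(0.02+0.003)<1/10$.

\paragraph{Going down.}
Let $h\le H/4$ with $r_i(h)\le1/4$, and let $j\in B_i(h)$. Then $\chi_i=\chi_j$ above height $h$. So~\eqref{eq:exchange} and Lemma~\ref{lem:distance} yield
\[
\int_0^h\phi\le\int_0^h\bigl(\|v_j\|^p-\delta\lambda_j+r_j+\zeta\beta_j\bigr)-2\delta h\,\lambda_i(4h).
\]
Average over $j$ as in Lemma~\ref{lem:average}. Since $\beta_i(h)=0$, we obtain
\begin{equation}\label{eq:ode}
F(h)\le\phi(h)+2\delta\bigl(\lambda_i(h)-\lambda_i(4h)\bigr).
\end{equation}
If instead $r_i(h)>1/4$, then~\eqref{eq:ode} still holds provided that $F(h)\le1/5$, by~\eqref{eq:phi}. Outside finitely many heights, $hF'(h)=\phi(h)-F(h)$. So as long as $F\le1/5$ on $[h_0,H/4]$,
\[
F(h_0)\le F(H/4)+2\delta\int_{h_0}^{H/4}\bigl(\lambda_i(h)-\lambda_i(4h)\bigr)\frac{dh}h\le\frac1{10}+2\delta\ell\log4<\frac15 .
\]
By continuity, $F<1/5$ on all of $(0,H/4]$. Near height $0$ the block of $i$ is $\{i\}$ and $\phi$ is constant, so $\phi<1/5$ there. By~\eqref{eq:phi}, $r_i(0)\le1/4$, and hence $q_i\le a_{\{i\}}$.

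\paragraph{The bottom.}
We have shown this for every strand with $q_i>0$. So every non-idle strand has a point assigned to it, and one of the $n+1$ strands, say $j$, is idle.

Suppose that $f(x)=i$ for some $x\ne z_i(0)$ with $\mu(x)>0$. Put $h=\|x-z_i(0)\|\le H/4$. Give strand $j$ the path
\[
z_j(u)=z_i(u)+(1-u/h)^+\,(x-z_i(0)),
\]
let it join the block of $i$ at height $h$, and reassign $x$ to it. The measure $\nu_\cN$ is unchanged. The last term of~\eqref{eq:energy} drops by $\Lambda\mu(x)h$. By~\eqref{eq:splitone}, the $\psi$ terms add at most $\delta(\ell+1)\mu(x)h\le\mu(x)h$ to the energy. By~\eqref{eq:phi} we have $\int_0^h\|v_i\|^p\le h(F(h)+0.003)\le h$, so the velocity terms add at most
\[
\mu(x)\int_0^h(\|v_i\|+1)^p\le2^p\mu(x)h .
\]
As $\Lambda=2^p+2$, the energy decreases, which is a contradiction.

Therefore $f(z_i(0))=i$ and $q_i\le a_{\{i\}}=\mu(z_i(0))$. In particular, distinct strands of positive mass $q_i$ start at distinct points. So $\nu_\cN\le\mu$. \qed

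\appendix
\section{Appendix}

\subsection{Minimax}\label{app:minimax}

\begin{proof}[Proof of Proposition~\ref{prop:minimax}]
On a finite set of inputs there are finitely many deterministic online algorithms of finite cost. Apply von Neumann's theorem to the payoff $\text{cost}-C\cdot\opt$. It gives a randomized algorithm of expected cost at most $C\cdot\opt+\kappa$ on each input in the set.

The marginals of a randomized algorithm assign a distribution on $M$ to every request history. Conversely, any such assignment can be implemented by optimal couplings, at no greater cost than any algorithm with these marginals. The assignments form a compact space in the product topology, and the cost on a fixed input is lower semicontinuous. The closed sets of assignments that are good for one input have the finite intersection property. So some assignment is good for all inputs.
\end{proof}

\subsection{Existence of optimal networks}\label{app:exist}

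Fix $\mu$ and $\nu$, and take a sequence of pairs $(\cN,f)$ along which $C$ times the energy plus $\OT(\nu,\nu_\cN)$ tends to its infimum. Pass to a subsequence on which $f$ and the points $z_i(0)$ are constant, and on which the masses $q_i$ and the pairwise merge heights converge. Here the merge height is $H$ for two strands that never merge. The limits define partitions $\cP(h)$, $h<H$. The $\psi$ terms converge by continuity of $\psi$ and bounded convergence, and the transport terms converge too.

The velocity terms equal $\sum_ig_{\{i\}}\int_0^H\|z_i'\|^p$. If $g_{\{i\}}\to0$, make strand $i$ a singleton at rest in the limit; this does not affect the $\psi$ terms. For every other strand, $\int_0^H\|z_i'\|^p$ is bounded. As $X$ is finite-dimensional and $p>1$, a further subsequence of the paths converges uniformly, and the integral is lower semicontinuous along it. Finally, make each block of the limit affine over its lifetime. By Jensen's inequality this does not raise the energy, so the resulting network is a minimizer.

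\end{document}
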